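\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Remarks}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\title{Free Group Factors and Matrix Ultraproducts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that no embedding of a free group factor into an ultraproduct of matrix algebras is existential. This disproves a conjecture of Hayes, Jekel and Kunnawalkam Elayavalli, and implies that no ultrapower of a free group factor is a matrix ultraproduct. We first treat free groups of large rank. By means of a stopped process of Jacobi type and of its matrix model, we show that a certain polynomial map separates the projections of the factor better than the pigeonhole principle allows in a matrix algebra. A compression then gives the result for every rank, and for every free product of two diffuse tracial von Neumann algebras with separable preduals.
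\end{abstract}
\maketitle

\section{Introduction}
Voiculescu showed that independent Haar unitary matrices are asymptotically free (cf.\ \cite{V91}). They therefore define a random embedding of the free group factor $L(\F_2)$ into an ultraproduct of matrix algebras. Later, Haagerup and Thorbj{\o}rnsen for Gaussian matrices, and Collins and Male for unitary ones, proved that operator norms of polynomials converge too (cf.\ \cite{HT}, \cite{CM}). Recently, Hayes, Jekel and Kunnawalkam Elayavalli conjectured that the random embedding is \emph{existential} (cf.\ \cite{HJK}). This means that any finite system of moment conditions which has a solution next to the random matrices has approximate solutions, with the same norm bounds, next to the generators of $L(\F_2)$. Behind the conjecture lies the older problem of comparing the first order theories of free group factors and of matrix algebras (cf.\ \cite{FHS}, \cite{GH}). Property Gamma does not tell them apart, since both sides lack it. Neither does the $1$-bounded entropy used in \cite{CIK} to distinguish factors without property Gamma, since it is infinite on both sides (cf.\ \cite{J1}).

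We show that the conjecture is false, and that no other choice of matrices repairs it: \emph{a free group factor has no existential embedding into any matrix ultraproduct} (Theorem \ref{main}). The same holds for free products of two diffuse algebras. It follows that these factors are not elementarily equivalent to matrix ultraproducts. This consequence alone would not exclude existential embeddings, and our claim of novelty concerns Theorem \ref{main}. Another discrepancy between matrices and their free limits, concerning entropy, is studied in \cite{J2}.

Part of our argument resembles Demni's construction of the free Jacobi process (cf.\ \cite{Dem}). There, a projection is carried along a free Brownian motion, its angle operator with another projection is followed up to an exit time, and the process is the limit of a matrix one. Here, we consider an \emph{arbitrary} projection of the factor. We move the generators, the projection follows them, and we stop when the angle between two copies of it reaches a prescribed size. The matrix model then shows that certain stopped configurations cannot exist. This last step is an overlap gap argument. The method is due to Gamarnik and Sudan (cf.\ \cite{GS}), who used it to refute a conjecture of the same kind on random regular graphs. The use of many correlated copies comes from \cite{RV}, and Gaussian versions appear in \cite{GJW}, \cite{GK}. The way we move the generators is a form of the malleable deformation of free group factors, which Popa combined with spectral gap in \cite{Po}.

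The paper has six more sections. Section 2 recalls the facts we need on ultraproducts, random matrices and free products. In section 3, we use a quantum expander to define a polynomial map $G$ whose covariance imitates that of a $p$-spin model. Section 4 studies $G$ on matrices, first arbitrary and then Gaussian. Section 5 introduces the process of Jacobi type and proves that $G$ separates projections in the free case. The main theorem is deduced in section 6, and section 7 lists some questions.

\section{Matrix ultraproducts and free products}
A \emph{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$. Embeddings are unital trace preserving $*$-homomorphisms. The matrix algebra $\Mat_n$ and the corners $eMe$ of a tracial algebra $M$ carry their normalized traces. We write $\|a\|_r=\tau(|a|^r)^{1/r}$, and $\|a\|$ for the operator norm.

A \emph{matrix ultraproduct} is a tracial ultraproduct $\prod_{\cU}\Mat_{n_i}$, where $\cU$ is an ultrafilter on any index set. Recall that projections and unitaries of a tracial ultraproduct lift to families of projections and of unitaries. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of an element are the limits of those of any bounded lift.

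\begin{defi}
An embedding $\iota:M\to\cM$ is \emph{existential} if there are an ultrapower $M^{\cV}$ and an embedding $\pi:\cM\to M^{\cV}$ such that $\pi\circ\iota$ is the diagonal embedding.
\end{defi}
This is the usual reformulation of the requirement that existential formulas with parameters in $M$ take the same value in $M$ and in $\cM$ (cf.\ \cite{FGHS}, \cite{GH}).

A \emph{Ginibre matrix} of size $n$ has independent centered complex Gaussian entries of variance $1/n$. A \emph{Ginibre array} is a finite family of independent Ginibre matrices. We shall use three known results.
\begin{itemize}
\item \emph{Asymptotic freeness} (cf.\ \cite{V91}, \cite{V98}, \cite{HP}). Take deterministic matrices, each bounded in norm uniformly in $n$, which converge jointly in $*$-distribution. Add finitely many independent Haar unitary and Ginibre matrices. Then all joint $*$-moments converge in probability. The added matrices become Haar unitaries and standard circular elements, $*$-free from each other and from the limit of the deterministic family. Moreover, the norm of a Ginibre matrix tends to $2$ in probability.
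\item \emph{Hastings' theorem} (cf.\ \cite{Ha}, and also \cite{BC}). For a pair $v=(v_1,v_2)$ of unitaries, set
\[
\Psi(a)=\tfrac14\,(v_1^*av_1+v_1av_1^*+v_2^*av_2+v_2av_2^*).
\]
For independent Haar unitaries in $\Mat_n$, the norm of $\Psi$ on the Hilbert space of traceless matrices tends to $\sqrt3/2$ in probability.
\item \emph{Gaussian concentration} (cf.\ \cite{Le}). Let $f$ be the supremum of a family of real linear forms in a centered Gaussian vector, each of variance at most $\sigma^2$. For $u>0$, each of the events $\{f\ge\E f+u\}$ and $\{f\le\E f-u\}$ has probability at most $e^{-u^2/2\sigma^2}$.
\end{itemize}
We call $v$ \emph{mixing} if $\|\Psi(a)\|_2\le\frac9{10}\|a\|_2$ whenever $\tau(a)=0$. Thus a Haar pair is mixing with probability tending to $1$.

A set is \emph{$r$-separated} if its points are at mutual distances at least $r$. A maximal $r$-separated subset of a set comes within $r$ of each of its points. By comparison of volumes, an $r$-separated subset of a ball of radius $R$ in a real normed space of dimension $\nu$ has cardinality at most
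\begin{equation}\label{pack}
(1+2R/r)^{\nu}.
\end{equation}

Finally, we need to find large free groups in corners. We denote by $L(\F_r)$, $1<r\le\infty$, the interpolated free group factors, and by $M_t$ the corner of trace $t$ of a II$_1$ factor $M$. The following facts are known.
\begin{enumerate}
\item[(a)] $L(\F_r)_t\cong L(\F_{1+(r-1)/t^2})$ and $L(\F_r)*L(\F_{r'})\cong L(\F_{r+r'})$ (cf.\ \cite{D94}, \cite{Ra}).
\item[(b)] If $A,C$ are II$_1$ factors and $j\ge2$ is an integer, then $(A*C)_{1/j}\cong A_{1/j}*C_{1/j}*L(\F_{j^2-1})$ (cf.\ \cite{DR}).
\item[(c)] If $A,B,C$ are tracial algebras, $B$ possibly absent, and $e$ is a minimal projection of $\Mat_j$, then (cf.\ \cite[Theorem 1.2]{D93})
\[
e\big(((\Mat_j\otimes A)\oplus B)*C\big)e\cong A*e\big((\Mat_j\oplus B)*C\big)e.
\]
\item[(d)] If $C$ is diffuse and $A\ne\C$, then $A*C$ is a II$_1$ factor (cf.\ \cite{Ue}).
\end{enumerate}

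\begin{lem}\label{corner}
Let $M$ be an interpolated free group factor, or a free product of two diffuse tracial algebras with separable preduals. For every integer $s\ge1$, some corner of $M$ is of the form $N*L(\F_s)$.
\end{lem}
\begin{proof}
By (b) with $j$ large, it suffices to find a corner which is a free product of two II$_1$ factors. For $L(\F_r)$, this follows from (a).

Let $M=A*C$ with $A,C$ diffuse. If $A$ has a central projection $z\ne0,1$, then (c) with $j=1$ and (d) show that $zMz$ is the free product of the diffuse algebra $zA$ and a II$_1$ factor. So, after passing to a corner and renaming, we may assume that $A$ is a II$_1$ factor and $C$ is diffuse. Write $A=\Mat_2\otimes A'$. By (c), a corner of $M$ is isomorphic to $A'*e(\Mat_2*C)e$. Both terms are II$_1$ factors, the second one by (d).
\end{proof}

\section{A polynomial map and its kernel}
The following constants are fixed throughout the paper. We have not tried to make them small.
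\begin{equation}\label{const}
m=10^6,\qquad k=m^2,\qquad \delta=m^{-2},\qquad L=2^{m^2},\qquad p=L^2.
\end{equation}
We also fix an integer $\ell$ such that $p\,(9/10)^{\ell}\le\delta^2$.

Let $\cW$ be the set of sequences $w=(\epsilon_1,g_1,\dots,\epsilon_p,g_p)$, where $\epsilon_j\in\{0,1\}$ and $g_j$ is one of the $4^{\ell}$ strings of length $\ell$ in the letters $v_1,v_1^*,v_2,v_2^*$. Put $D=|\cW|$.

\begin{defi}
In a tracial algebra, let $v=(v_1,v_2)$ be a pair of unitaries and let $x=(x_{iw})$, $1\le i\le m$, $w\in\cW$, be any array of elements. For a projection $P$, we set $S_P=1-2P$ and
\[
F_w(P)=D^{-1/2}\,S_P^{\epsilon_1}g_1\,S_P^{\epsilon_2}g_2\cdots S_P^{\epsilon_p}g_p,
\qquad
G(P)=\Big(\sum_{w\in\cW}x_{iw}F_w(P)\Big)_{1\le i\le m}.
\]
We say that $G$ is \emph{the map attached to} $(v,x)$.
\end{defi}
Each coordinate of $G(P)$ is a fixed $*$-polynomial in $v,x,P$. For an $m$-tuple $a=(a_i)$ and a finite column $A=(A_\omega)$, such as $F(P)=(F_w(P))_w$, we use the norms
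\[
|a|_1=\frac1m\sum_{i=1}^m\|a_i\|_1,\qquad \|A\|_2=\Big(\sum_\omega\|A_\omega\|_2^2\Big)^{1/2}.
\]
Since $S_P$ is unitary, $\|F(P)\|_2=1$. Replacing the factors $S_P$ by $S_Q$ one at a time gives
\begin{equation}\label{lip}
\|F(P)-F(Q)\|_2\le 2p\,\|P-Q\|_2.
\end{equation}
Now define
\[
K(P,Q)=\sum_{w\in\cW}F_w(P)^*F_w(Q),\qquad \kappa(P,Q)=\big(1-\|P-Q\|_2^2\big)^p\in[0,1].
\]
The derivative of $r\mapsto(1-r^2)^p$ on $[0,1]$ is at most $2p/\sqrt{2p-1}\le2L$ in absolute value. Hence
\begin{equation}\label{klip}
|\kappa(P,Q)-\kappa(P',Q')|\le2L\,\big(\|P-P'\|_2+\|Q-Q'\|_2\big).
\end{equation}
The purpose of the strings $g_j$ is to make the operator $K(P,Q)$ almost scalar, uniformly in $P$ and $Q$.

\begin{lem}\label{kernel}
If $v$ is mixing, then for all projections $P,Q$,
\[
\|K(P,Q)-\kappa(P,Q)1\|_2\le\delta^2,\qquad
\|F(P)-F(Q)\|_2^2\le2L^2\|P-Q\|_2^2+2\delta^2.
\]
\end{lem}
\begin{proof}
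Put $\Theta(a)=\frac12(a+S_PaS_Q)$. Averaging successively over $\epsilon_1,g_1,\epsilon_2,g_2,\dots$, we find that $K(P,Q)=a_p$, where $a_0=1$ and $a_j=\Psi^{\ell}\Theta(a_{j-1})$. Both $\Psi$ and $\Theta$ are contractions for $\|\cdot\|_2$. Set
\[
\theta=\tau(\Theta(1))=1-\tfrac14\|S_P-S_Q\|_2^2=1-\|P-Q\|_2^2.
\]
Since $v$ is mixing, $\|\Psi^{\ell}\Theta(1)-\theta1\|_2\le(9/10)^{\ell}$. Therefore
\[
\|a_j-\theta^j1\|_2\le\|a_{j-1}-\theta^{j-1}1\|_2+(9/10)^{\ell},
\]
which proves the first inequality. The second follows from $\|F(P)-F(Q)\|_2^2=2-2\,\mathrm{Re}\,\tau(K(P,Q))$ and $1-\theta^p\le p(1-\theta)$.
\end{proof}

\section{Separation of projections: the matrix case}

\subsection{Arbitrary matrices}
We begin with the pigeonhole principle that will fail in the free case.

\begin{pro}\label{pigeon}
There is $n_0$ with the following property. If $n\ge n_0$ and $G$ is any map from the projections of $\Mat_n$ to $(\Mat_n)^m$, then at least one of the following holds:
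\begin{itemize}
\item some projection $P$ satisfies $|G(P)|_1\ge5m$;
\item some projections $P,Q$ satisfy $\|P-Q\|_2\ge3/L$ and $|G(P)-G(Q)|_1\le1/10$.
\end{itemize}
\end{pro}
\begin{proof}
Let $q=\lfloor n/2\rfloor$ and $\nu=q^2$. On the $\nu$-dimensional Euclidean space of Hermitian matrices in $(\Mat_q,\|\cdot\|_2)$, the GUE law has density $(\nu/2\pi)^{\nu/2}\exp(-\nu\|h\|_2^2/2)$. The unit ball has volume at most $(2\pi e/\nu)^{\nu/2}$, so every ball of radius $r$ has probability at most $(\sqrt e\,r)^{\nu}$. For large $q$, the set $\{\|h\|\le3\}$ has probability at least $1/2$. Hence it contains a $24/L$-separated subset with at least $\frac12(L/40)^{\nu}$ points.

To such a point $h$, with $b=h/3$, we attach the projection
\[
P_h=\frac12\begin{pmatrix}1+b&\sqrt{1-b^2}\\ \sqrt{1-b^2}&1-b\end{pmatrix}\oplus0_{n-2q}.
\]
The diagonal blocks give $\|P_h-P_{h'}\|_2^2\ge\frac{q}{18n}\|h-h'\|_2^2$. As $q\ge n/3$, we obtain a $3/L$-separated set of at least $\frac12(L/40)^{n^2/9}$ projections.

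If both alternatives fail, $G$ maps this set injectively onto a $1/10$-separated subset of a ball of radius $5m$, in a normed space of real dimension $2mn^2$. By (\ref{pack}),
\[
\tfrac12(L/40)^{n^2/9}\le(1+100m)^{2mn^2}.
\]
This is false, because $\frac19\log(L/40)>10^{10}$ and $2m\log(1+100m)<10^8$.
\end{proof}

\subsection{Gaussian matrices}
For an array $X=(X_{i\omega})$, $1\le i\le m$, $\omega\in\Omega$, and a column $A=(A_\omega)_{\omega\in\Omega}$, we write $XA=(\sum_\omega X_{i\omega}A_\omega)_{i\le m}$. For two columns, we write $A^*B=\sum_\omega A_\omega^*B_\omega$.

\begin{lem}\label{gauss}
Let $X$ be a Ginibre array of size $n$ and let $A^1,\dots,A^q$ be deterministic nonzero columns. Put
\[
\Gamma_{jl}=(A^j)^*A^l,\qquad \Lambda=\sum_{j,l=1}^q\|\Gamma_{jl}\|_1,\qquad f=\frac1q\sum_{j=1}^q|XA^j|_1.
\]
Then
\begin{equation}\label{mean}
\frac{\tau(\Gamma_{jj})^{3/2}}{\sqrt2\,\|\Gamma_{jj}\|_2}\le\E\,|XA^j|_1\le\|A^j\|_2,
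\end{equation}
and for $u>0$ and either sign,
\begin{equation}\label{conc}
\Prob\big(\pm(f-\E f)\ge u\big)\le\exp(-mq^2n^2u^2/\Lambda).
\end{equation}
\end{lem}
\begin{proof}
A coordinate $H$ of $XA^j$ has the law of $Y\Gamma_{jj}^{1/2}$, where $Y$ is a single Ginibre matrix. Wick's formula gives
\[
\E\|H\|_2^2=\tau(\Gamma_{jj})=\|A^j\|_2^2,\qquad
\E\|H\|_4^4=\tau(\Gamma_{jj}^2)+\tau(\Gamma_{jj})^2\le2\|\Gamma_{jj}\|_2^2.
\]
Then (\ref{mean}) follows from $\|H\|_1\le\|H\|_2$ and from H\"older's inequality
$\E\|H\|_2^2\le(\E\|H\|_1)^{2/3}(\E\|H\|_4^4)^{1/3}$.

By duality, $f$ is the supremum, over all families of contractions $B_{ij}\in\Mat_n$, of
\[
\frac1{mq}\sum_{i,\omega}\mathrm{Re}\,\tau\Big(X_{i\omega}\sum_jA^j_\omega B_{ij}\Big).
\]
For a fixed matrix $C$, the variance of $\mathrm{Re}\,\tau(YC)$ is $\|C\|_2^2/2n^2$. For each $i$,
\[
\sum_\omega\Big\|\sum_jA^j_\omega B_{ij}\Big\|_2^2=\sum_{j,l}\tau(B_{ij}^*\Gamma_{jl}B_{il})\le\Lambda.
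\]
So each of these linear forms has variance at most $\Lambda/(2mq^2n^2)$, and Gaussian concentration gives (\ref{conc}).
\end{proof}

Taking $q=1$, we get in particular, for every deterministic column $A$,
\begin{equation}\label{one}
\Prob\big(|XA|_1>(1+u)\|A\|_2\big)\le e^{-n^2u^2}.
\end{equation}

\begin{lem}\label{chain}
Let $V$ be a deterministic mixing pair in $\Mat_n$, let $X=(X_{iw})$ be a Ginibre array, and let $G$ be attached to $(V,X)$. With probability at least $1-e^{-n^2}$, all projections $P,Q\in\Mat_n$ satisfy
\[
|G(P)|_1\le4m,\qquad\text{and}\qquad \|P-Q\|_2\le\delta/L\ \Longrightarrow\ |G(P)-G(Q)|_1\le60/m.
\]
\end{lem}
\begin{proof}
For $j\ge0$, let $r_j=2^{-j}\delta/p$ and let $\cN_j$ be a maximal $r_j$-separated set of projections for $\|\cdot\|_2$. Projections lie in the unit ball of a real space of dimension $n^2$. So (\ref{pack}) gives
\[
|\cN_j|\le(3/r_j)^{n^2}\le e^{(2m^2+j)n^2}.
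\]
We apply (\ref{one}) with $u_j=\sqrt{5m^2+3j}$, noting that $1+u_j\le3m+2j$. Outside an event of probability at most
\[
e^{-3m^2n^2}+2\sum_{j\ge0}e^{-(m^2+j-1)n^2}\le e^{-n^2},
\]
we have $|G(P)|_1\le3m$ for all $P\in\cN_0$, and
\begin{equation}\label{incr}
|G(P)-G(Q)|_1\le(3m+2j)\,\|F(P)-F(Q)\|_2
\end{equation}
for all $j\ge0$, $P\in\cN_j$ and $Q\in\cN_j\cup\cN_{j+1}$.

Given any projection $P$, choose $P_j\in\cN_j$ within $r_j$ of $P$. By (\ref{lip}), $\|F(P_j)-F(P_{j+1})\|_2\le3\delta2^{-j}$. Since $G$ is continuous, (\ref{incr}) yields
\[
|G(P)-G(P_0)|_1\le3\delta\sum_{j\ge0}2^{-j}(3m+2j)=3\delta(6m+4)\le24/m.
\]
This proves the first assertion.

If $\|P-Q\|_2\le\delta/L$, the approximations $P_0,Q_0\in\cN_0$ satisfy $\|P_0-Q_0\|_2\le2\delta/L$. Lemma \ref{kernel} then gives $\|F(P_0)-F(Q_0)\|_2\le4\delta$, so that $|G(P_0)-G(Q_0)|_1\le12/m$ by (\ref{incr}). Adding the two errors $24/m$ proves the second assertion.
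\end{proof}

\subsection{Correlated copies}
Fix $t\in[0,1]$ and real numbers $\alpha,\beta$ such that
\begin{equation}\label{ab}
1/2\le\alpha-\beta\le4.
\end{equation}
For a family $(P_a,Q_a)_{1\le a\le2k}$ of pairs of projections in a tracial algebra, set
\[
c_{ab}=(1-t+t\mathbf 1_{\{a=b\}})\big[\kappa(P_a,P_b)+\kappa(Q_a,Q_b)-\kappa(P_a,Q_b)-\kappa(Q_a,P_b)\big].
\]
\begin{defi}
The family is a \emph{$(\rho,\eta)$-cluster}, with parameters $(t,\alpha,\beta)$, if for all $a$ and all $b\ne a$,
\[
\|P_a-P_1\|_2\le\rho/L,\quad\|Q_a-Q_1\|_2\le\rho/L,\quad|c_{aa}-\alpha|\le\eta,\quad|c_{ab}-\beta|\le\eta.
\]
\end{defi}

Proposition \ref{pigeon} and Lemma \ref{chain} show that, for Gaussian matrices, $G$ takes nearly the same value at some pair of well separated projections. The next result says that this cannot happen throughout a cluster.

\begin{pro}\label{gap}
Let $V$ be a deterministic mixing pair in $\Mat_n$ and let $X^0,\dots,X^{2k}$ be independent Ginibre arrays. For $1\le a\le2k$, let $G^a$ be the map attached to $(V,\sqrt{1-t}\,X^0+\sqrt t\,X^a)$. With probability at least $1-(2k+1)e^{-n^2}$, every $(2,\delta)$-cluster in $\Mat_n$ satisfies
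\[
\max_{1\le a\le2k}|G^a(P_a)-G^a(Q_a)|_1\ge1/5.
\]
\end{pro}
\begin{proof}
Let $\cN$ be a maximal $\delta/L$-separated set of projections of $\Mat_n$. Let $\mathcal C$ be the set of $(3,17\delta)$-clusters whose members all belong to $\cN$. It is a deterministic set. To specify one of its elements, we choose $P_1$ and $Q_1$, and then fewer than $4k$ points of $\cN$, each in a given ball of radius $3/L$. By (\ref{pack}) and (\ref{const}),
\begin{equation}\label{count}
|\mathcal C|\le(3L/\delta)^{2n^2}(1+6/\delta)^{4kn^2}\le\exp\big((2+4\log(7m^2))\,m^2n^2\big)\le e^{125m^2n^2}.
\end{equation}

Fix an element of $\mathcal C$ and put $H_a=G^a(P_a)-G^a(Q_a)$. We regard $\mathbf X=(X^0,\dots,X^{2k})$ as a single Ginibre array, with $\Omega=\{0,\dots,2k\}\times\cW$. Let $Z_a=F(P_a)-F(Q_a)$. Let $C^a$ be the column whose block $0$ is $\sqrt{1-t}\,Z_a$, whose block $a$ is $\sqrt t\,Z_a$, and whose other blocks vanish. Then
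\[
H_a=\mathbf XC^a,\qquad (C^a)^*C^b=(1-t+t\mathbf 1_{\{a=b\}})\,Z_a^*Z_b.
\]
By Lemma \ref{kernel}, $\|(C^a)^*C^b-c_{ab}1\|_2\le4\delta^2$. Hence $(C^a)^*C^b$ is within $18\delta$ of $\alpha1$ if $a=b$, and of $\beta1$ otherwise.

We remove the common part $\beta$ by taking differences. For $1\le j\le k$, set $A^j=C^{2j-1}-C^{2j}$. With $\sigma^2=2(\alpha-\beta)\in[1,8]$, the matrices $\Gamma_{jl}=(A^j)^*A^l$ satisfy
\[
\|\Gamma_{jl}-\sigma^2\mathbf 1_{\{j=l\}}1\|_2\le72\delta.
\]
We now apply Lemma \ref{gauss}, with $q=k$, to $f=\frac1k\sum_j|H_{2j-1}-H_{2j}|_1$. We have
\[
\Lambda\le8k+72\delta k^2=80k,\qquad
\E f\ge\frac{(\sigma^2-72\delta)^{3/2}}{\sqrt2\,(\sigma^2+72\delta)}\ge\frac23.
\]
Thus (\ref{conc}), with $u=1/6$, gives
\[
\Prob(f\le1/2)\le\exp(-m^3n^2/2880)\le e^{-300m^2n^2}.
\]
By (\ref{count}), with probability at least $1-e^{-n^2}$ every element of $\mathcal C$ has $f>1/2$, and therefore $\max_a|H_a|_1>1/4$.

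Assume this, and assume that the conclusion of Lemma \ref{chain} holds for each of the $2k$ maps $G^a$. That lemma applies because $\sqrt{1-t}\,X^0+\sqrt t\,X^a$ is a Ginibre array. Take any $(2,\delta)$-cluster and replace each of its projections by a point of $\cN$ within $\delta/L$. Distances change by at most $2\delta/L$. By (\ref{klip}), each $c_{ab}$ changes by at most $16\delta$. So the new family belongs to $\mathcal C$. Each $G^a(P_a)-G^a(Q_a)$ changes by at most $120/m$ in the norm $|\cdot|_1$, and $1/4-120/m\ge1/5$.
\end{proof}

\section{Separation of projections: the free case}
Put $s=2+2mD$. In this section, $N$ is a tracial algebra with separable predual which embeds into a matrix ultraproduct, and
\[
M=N*L(\F_s).
\]
A circular element generates a copy of $L(\F_2)$. So $M$ is generated by $N$, two Haar unitaries $v=(v_1,v_2)$ and an array $x=(x_{iw})$ of standard circular elements, all $*$-free. We denote by $G$ the map attached to $(v,x)$.

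\subsection{A process of Jacobi type}
Let $\widetilde M$ be freely generated by $N$, $v_1$, $v_2$ and $2k+1$ circular arrays $x^0,\dots,x^{2k}$. For $t\in[0,1]$ and $1\le a\le2k$, set
\[
x^a(t)=\sqrt{1-t}\,x^0+\sqrt t\,x^a.
\]
These arrays have the joint law, at time $1$, of complex free Brownian motions which coincide until time $1-t$ and then move freely from each other. Each $x^a(t)$ is a circular array, free from $N$ and $v$. Hence there is an embedding
\[
\pi^a_t:M\to\widetilde M
\]
which fixes $N$ and $v$ and sends $x$ to $x^a(t)$.

For a projection $P\in M$, we write $P_a(t)=\pi_t^a(P)$ and consider the angle operator
\[
J^P_t=P_1(t)P_2(t)P_1(t).
\]
It plays the role of the free Jacobi process of \cite{Dem}. We only need its first moment, which measures the distance between two copies:
\[
\|P_1(t)-P_2(t)\|_2^2=2\big(\tau(P)-\tau(J_t^P)\big).
\]
This quantity vanishes at $t=0$ and is continuous in $t$. Indeed, $t\mapsto\pi^a_t(y)$ is continuous for $\|\cdot\|_2$ when $y$ is a $*$-polynomial in $N,v,x$. Such elements are dense in $M$ for $\|\cdot\|_2$, and the maps $\pi_t^a$ are isometric.

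\begin{lem}\label{stop}
Let $P,Q\in M$ be projections with $\|P-Q\|_2\ge2/L$. There exist $T\in[0,1]$ and $\alpha,\beta$ satisfying (\ref{ab}) such that $(P_a(T),Q_a(T))_{a\le2k}$ is a $(1,0)$-cluster with parameters $(T,\alpha,\beta)$.
\end{lem}
\begin{proof}
Let $T$ be the first time at which
\[
\max\big(\tau(P)-\tau(J^P_t),\ \tau(Q)-\tau(J^Q_t)\big)=\frac1{2L^2},
\]
and let $T=1$ if there is no such time. Write $P_a=P_a(T)$ and $Q_a=Q_a(T)$. By continuity, $\|P_1-P_2\|_2$ and $\|Q_1-Q_2\|_2$ are at most $1/L$. If $T<1$, one of them equals $1/L$.

Every permutation of $x^1,\dots,x^{2k}$ extends to a trace preserving automorphism of $\widetilde M$ which permutes the maps $\pi^a_T$ accordingly. So the distance bounds hold for all pairs of indices, $c_{aa}$ takes a single value $\alpha$, and $c_{ab}$ takes a single value $\beta$ for $a\ne b$. Both values lie in $[-2,2]$.

Since $\kappa(P,Q)\le(1-4/p)^p\le e^{-4}$, we have $\alpha=2-2\kappa(P,Q)\ge2-2e^{-4}$. If $T=1$, then $\beta=0$. If $T<1$, one of $\kappa(P_1,P_2)$ and $\kappa(Q_1,Q_2)$ equals $(1-1/p)^p\le e^{-1}$. As $0\le\kappa\le1$, this gives $\beta\le1+e^{-1}$. In both cases,
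\[
\alpha-\beta\ge1-2e^{-4}-e^{-1}>1/2.\qedhere
\]
\end{proof}

\subsection{The matrix model of the stopped process}
We now compare the cluster of Lemma \ref{stop} with Proposition \ref{gap}.

\begin{teo}\label{free}
All projections $P,Q$ of $M=N*L(\F_s)$ satisfy
\[
|G(P)|_1\le4m,\qquad\text{and}\qquad\|P-Q\|_2\ge2/L\ \Longrightarrow\ |G(P)-G(Q)|_1\ge1/5.
\]
\end{teo}
\begin{proof}
It suffices to prove both inequalities when $\|P-Q\|_2\ge2/L$, since for the first one we may take $Q=1-P$. Let $T,\alpha,\beta$ be given by Lemma \ref{stop}. These numbers are fixed before any matrix is drawn.

By the assumption on $N$, a countable generating family of $N$ is the limit in $*$-distribution of deterministic matrices, each bounded uniformly in the size $n$, as $n$ runs through an infinite set $I$ of integers. For $n\in I$, draw independently a Haar pair $V$ and Ginibre arrays $X^0,\dots,X^{2k}$. Define the maps $G^a$ as in Proposition \ref{gap}, with $t=T$. We use Hastings' theorem, and then apply Lemma \ref{chain} and Proposition \ref{gap} conditionally on $V$. With probability tending to $1$:
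\begin{enumerate}
\item all the Ginibre matrices have norm at most $3$;
\item $|G^1(R)|_1\le4m$ for every projection $R\in\Mat_n$;
\item the conclusion of Proposition \ref{gap} holds with parameters $(T,\alpha,\beta)$.
\end{enumerate}
Moreover, each joint $*$-moment of our matrices converges in probability to the corresponding moment of the generators of $\widetilde M$. There are countably many moments. By a diagonal argument, we can choose one outcome for each large $n\in I$ so that (1)--(3) hold and all moments converge. For a nonprincipal ultrafilter $\cU$ on $I$, these matrices define an embedding of $\widetilde M$ into $\prod_{\cU}\Mat_n$.

Lift the images of $P_a(T)$ and $Q_a(T)$ to projections $P_a^{(n)}$ and $Q_a^{(n)}$. Since $G$ is given by $*$-polynomials, the sequence $G^a(P_a^{(n)})$ is a bounded lift of the image of $\pi_T^a(G(P))$, and likewise for $Q$. Embeddings preserve $\|\cdot\|_1$. Hence, for every $a$,
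\[
\lim_{\cU}|G^a(P^{(n)}_a)|_1=|G(P)|_1,\qquad
\lim_{\cU}|G^a(P^{(n)}_a)-G^a(Q^{(n)}_a)|_1=|G(P)-G(Q)|_1.
\]
The first inequality now follows from (2).

The family $(P_a(T),Q_a(T))_a$ is a $(1,0)$-cluster, and the mutual distances of the lifts converge along $\cU$. So the lifts form a $(2,\delta)$-cluster for $\cU$-almost all $n$. By (3), the largest of the $2k$ numbers $|G^a(P^{(n)}_a)-G^a(Q^{(n)}_a)|_1$ is then at least $1/5$. All of them tend to $|G(P)-G(Q)|_1$, which proves the second inequality.
\end{proof}

\begin{note}
1/ No modulus of continuity for $\tau(J_t^P)$ is needed. The time $T$ may be arbitrarily small, because the constants in Proposition \ref{gap} do not depend on $t$. This is why the theorem covers all projections of $M$.\\
2/ The argument does not apply to the projections found in Proposition \ref{pigeon}. In $\Mat_n$, there is no homomorphism which carries them along when the Gaussian array is moved.
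\end{note}

\section{Existential embeddings: the general setting}
It remains to put Theorem \ref{free} and Proposition \ref{pigeon} together in a compressed algebra.

\begin{teo}\label{main}
Let $M$ be $L(\F_r)$ with $1<r\le\infty$, or a free product of two diffuse tracial algebras with separable preduals. Then no embedding of $M$ into a matrix ultraproduct is existential.
\end{teo}
\begin{proof}
Suppose that $\iota:M\to\cM=\prod_{\cU}\Mat_{n_i}$ and $\pi:\cM\to M^{\cV}$ are embeddings whose composition is the diagonal one. Let $e\in M$ be a nonzero projection. Lifting $\iota(e)$ to projections shows that $\iota(e)\cM\iota(e)$ is a matrix ultraproduct. The map $\pi$ sends it into $eM^{\cV}e=(eMe)^{\cV}$. So our assumption passes to corners, and by Lemma \ref{corner} we may suppose that $M=N*L(\F_s)$ with $s=2+2mD$. The algebra $N$ embeds into $\cM$, so Theorem \ref{free} applies to $M$.

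Projections of $M^{\cV}$ lift to projections of $M$. Therefore all projections $P,Q\in M^{\cV}$ satisfy
\begin{equation}\label{final}
|G(P)|_1\le4m,\qquad\|P-Q\|_2\ge3/L\ \Longrightarrow\ |G(P)-G(Q)|_1\ge1/5.
\end{equation}
Applying $\pi$, we see that (\ref{final}) also holds in $\cM$, for the map attached to $(\iota(v),\iota(x))$.

Lift $\iota(v)$ to pairs of unitaries and $\iota(x)$ to uniformly bounded arrays. Let $G^{(i)}$ be the attached map on the projections of $\Mat_{n_i}$. Since $\cM$ is infinite dimensional, $n_i\to\infty$ along $\cU$. Hence one of the two alternatives of Proposition \ref{pigeon} holds for $G^{(i)}$ for $\cU$-almost all $i$. The first gives a projection $P\in\cM$ with $|G(P)|_1\ge5m$. The second gives projections $P,Q\in\cM$ with $\|P-Q\|_2\ge3/L$ and $|G(P)-G(Q)|_1\le1/10$. Each contradicts (\ref{final}).
\end{proof}

As a special case, we obtain:
\begin{cor}
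For $2\le r\le\infty$, the embedding of $L(\F_r)$ into $\prod_{\cU}\Mat_n$ defined almost surely by $r$ independent Haar unitary matrices is not existential, for any nonprincipal ultrafilter $\cU$ on the integers. Thus the existential embedding conjecture of \cite{HJK} is false.
\end{cor}

\begin{cor}
Let $M$ be as in Theorem \ref{main}. No ultrapower of $M$ is isomorphic to a matrix ultraproduct, and $M$ is not elementarily equivalent to a matrix ultraproduct.
\end{cor}
\begin{proof}
The diagonal embedding of $M$ into an ultrapower is existential, which gives the first assertion. By the Keisler--Shelah theorem, elementarily equivalent tracial algebras have isomorphic ultrapowers (cf.\ \cite{GH}). An ultrapower of a matrix ultraproduct is again a matrix ultraproduct, along the product ultrafilter. So the second assertion follows from the first.
\end{proof}

\section{Conclusion and open questions}
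Free group factors and matrix ultraproducts contain approximate copies of the same finite tuples, so statements with a single block of quantifiers cannot distinguish them. The statement used above has two blocks: for all $(v,x)$, there exist projections at which $G$ is large or nearly takes the same value twice. It holds in large matrix algebras by counting, and it fails in $L(\F_s)$ because every projection can be moved continuously with the generators.

Several questions are left open. We prove nothing about the weaker conjecture of \cite{HJK}, a random matrix form of the Akemann--Ostrand property. Our polynomial is enormous, and it would be interesting to find a short one, written directly in the two generators of $\F_2$. Finally, the hyperfinite II$_1$ factor does embed existentially into matrix ultraproducts, and one may ask whether the factor of any nonamenable group does.

\end{document}
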